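\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\id}{{\rm id}}
\newcommand{\ball}{{\mathbb B}}
\newcommand{\cO}{{\cal O}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\lra}{\longrightarrow}

\numberwithin{equation}{section}
\newtheorem{unit}[equation]{}
\newenvironment{abs}{\begin{unit}\rm}{\end{unit}}
\newenvironment{theorem}{\begin{unit}{\bf Theorem.}}{\end{unit}}
\newenvironment{proposition}{\begin{unit}{\bf Proposition.}}{\end{unit}}
\newenvironment{corollary}{\begin{unit}{\bf Corollary.}}{\end{unit}}
\newenvironment{remark}{\begin{unit}{\bf Remark.}\rm}{\end{unit}}
\newenvironment{example}{\begin{unit}{\bf Example.}\rm}{\end{unit}}
\newenvironment{proof}{\noindent{\em Proof}.}{\hfill$\Box$\par\medskip}

\begin{document}

\title{Chern classes of holomorphic affine connections}
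\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

By a theorem of Atiyah \cite{Ati}, a compact K\"ahler manifold with a holomorphic affine connection has vanishing rational Chern classes. For an arbitrary compact complex manifold $X$ of dimension $n$ with such a connection, Inoue, Kobayashi and Ochiai \cite{IKO} obtained in 1980 the weaker conclusion
\[c_k(X)=0 \quad\mbox{in } H^{2k}(X,\QQ) \qquad\mbox{for } 2k\ge n\]
(see \ref{vanishing}). This leaves the problem of whether the lower Chern classes vanish too. We show that they need not, and that the bound $2k\ge n$ is optimal in every even dimension:

\medskip

\noindent{\bf Theorem.} {\em Let $k\ge1$.
\begin{enumerate}
\item If $n\ge 2k+2$, or if $(k,n)=(1,3)$, then there is a compact complex manifold $X$ of dimension $n$ with a torsion free holomorphic affine connection such that all monomials of weight at most $k$ in $c_1(X),\dots,c_k(X)$ are nonzero in $H^*(X,\QQ)$.
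\item For every nonzero $P\in\QQ[c_1,\dots,c_k]$, homogeneous of weight $k$, there is a compact complex manifold $X$ of dimension $3k$ with a torsion free holomorphic affine connection such that $P(c_1(X),\dots,c_k(X))\ne0$ in $H^{2k}(X,\QQ)$.
\end{enumerate}
Here $c_j$ has weight $j$.}

\medskip

\noindent Thus an affine connection imposes no relation on the rational Chern classes that is valid in all dimensions. Three is the least dimension in which a nonzero class can occur. The manifolds in 1.) also have nonzero rational Pontryagin classes $p_j$ for $2j\le k$.

The earlier results on the problem are vanishing theorems. Atiyah's argument extends to Fujiki's class $\cal C$ (see \cite{BDG}), and McKay \cite{McK} found the corresponding relations for general holomorphic Cartan geometries on K\"ahler manifolds. The classical non-K\"ahler manifolds with an affine connection, such as parallelizable manifolds and the surfaces of \cite{IKO}, have flat tangent bundle and hence no rational Chern classes; see \cite{BD} for this circle of questions. We know of no published example with a nonzero rational Chern class.

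There is a parallel problem for holomorphic normal projective connections. Here Gunning's relations
\[(n+1)^j\,c_j(X)=\binom{n+1}{j}\,c_1(X)^j \quad\mbox{in } H^{2j}(X,\QQ)\]
hold for all $j$ if $X$ is compact K\"ahler, and for $2j\ge n$ on any compact $X$ (\cite{Gun}, \cite{KO}). They are empty for $j=1$. The same examples show that this bound, too, is optimal in even dimension:

\medskip

\noindent{\bf Corollary.} {\em For every $n\ge6$ there is a compact complex manifold of dimension $n$ with a holomorphic normal projective connection on which Gunning's relation fails for every $j$ with $2\le j\le n/2-1$.}

\medskip

\noindent One degree remains undecided in both problems, namely $(n-1)/2$ for odd $n\ge5$.

The examples are torus bundles over products of ball quotients. Their cotangent bundles are sums of twisted first jet bundles of the factors. The Atiyah classes of these jet bundles are scalar, and the curvature of the torus bundle is chosen so that they become zero upstairs. In de Rham cohomology the canonical classes of the factors only become equal to classes of holomorphic $2$--forms. Arithmetic ball quotients have enough such forms for the powers of these classes to survive.


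\section{Connections and ball quotients}

We collect the facts that will be used. Notation is fixed in \ref{notation}.

\begin{abs}\label{conn}
{\bf Holomorphic connections.} (\cite{Ati}). Let $E$ be a holomorphic vector bundle on a complex manifold $X$, with transition matrices $g_{\alpha\beta}$. The cocycle $g_{\alpha\beta}^{-1}dg_{\alpha\beta}$ defines the Atiyah class
\[a(E)\in H^1(X,{\cal E}nd(E)\otimes\Omega^1_X).\]
It commutes with pull--back. Up to sign it is the class of the first jet sequence
\[0\lra\Omega^1_X\otimes E\lra J_1(E)\lra E\lra0,\]
and it vanishes exactly when $E$ has a holomorphic connection. A smooth connection on $E$ with $(0,1)$--part $\bar\partial$ is holomorphic if and only if its curvature has type $(2,0)$.

A {\em holomorphic affine connection} is a holomorphic connection on $T_X$, or equivalently on $\Omega^1_X$. Subtracting half of its torsion makes it torsion free. A torsion free holomorphic affine connection induces a holomorphic normal projective connection (\cite{KO}).
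\end{abs}

\begin{abs}\label{vanishing}
{\bf The known vanishing.} (\cite{IKO}). Let $X$ be compact of dimension $n$, with a holomorphic affine connection. By Chern--Weil theory, a rational polynomial of weight $k\ge1$ in the Chern classes is represented by a closed holomorphic $2k$--form $\psi$. If $2k>n$, then $\psi=0$. If $2k=n$, then $\psi$ is cohomologous to $\bar\psi$ because its class is real. Hence $\int_X\psi\wedge\bar\psi=\int_X\psi\wedge\psi=0$, and again $\psi=0$.
\end{abs}

\begin{abs}\label{jets}
{\bf The first jet bundle of a ball quotient.} Let $Y=\Gamma\backslash\ball^k$, where $\Gamma\subset{\rm PU}(k,1)$ is a torsion free cocompact lattice. We call $Y$ a {\em ball quotient}. The invariant hermitian metric on $K_Y$ has curvature $-2\pi i\,\theta$, where $\theta$ is an invariant K\"ahler form representing $c_1(K_Y)$. Put $J_Y=J_1(K_Y)\otimes K_Y^{-1}$. The class of the extension
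\begin{equation}\label{ext}
0\lra\Omega^1_Y\lra J_Y\lra\cO_Y\lra0
\end{equation}
is a nonzero multiple of $[\theta]\in H^1(Y,\Omega^1_Y)$, and $\det J_Y=K_Y$.

For a line bundle $L$ and $m\ne0$, the bundles $J_1(L^m)\otimes L^{-m}$ and $J_1(L)\otimes L^{-1}$ are naturally isomorphic. On $\PP_k$ this gives ${\rm SL}(k+1)$--equivariant isomorphisms
\[J_1(K_{\PP_k})\otimes K_{\PP_k}^{-1}\simeq J_1(\cO(1))\otimes\cO(-1)\simeq H^0(\PP_k,\cO(1))\otimes\cO(-1).\]
Restrict to $\ball^k$ and trivialize $\cO(-1)$ there. We find that $J_Y$ has transition matrices $g=uA$, with $u$ a holomorphic function and $A$ a constant matrix. Then $g^{-1}dg=\frac1{k+1}\,d\log\det g\cdot\id$, so
\begin{equation}\label{scalar}
a(J_Y)=\frac1{k+1}\,\id\otimes a(K_Y).
\end{equation}
This is the first order case of the flatness of jet bundles on manifolds with a projective structure (\cite{Bis}, Theorem~3.7); for the Atiyah classes of such jet bundles see also \cite{JR}, Theorem~2.1. As $Y$ is K\"ahler, (\ref{ext}) and (\ref{scalar}) give the familiar formula
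\begin{equation}\label{chernY}
c(Y)=(1-h)^{k+1},\qquad h=\frac{[\theta]}{k+1}.
\end{equation}
\end{abs}

\begin{abs}\label{albanese}
{\bf Albanese varieties of arithmetic ball quotients.} Let $F'/F$ be a CM extension with $F\ne\QQ$, and let $k\ge2$. Consider the Shimura varieties attached to a hermitian space over $F'$ which has signature $(k,1)$ at one real place of $F$ and is definite at the others. At sufficiently small level $U$, their components over $\CC$ are ball quotients by arithmetic lattices. Extending work of Murty and Ramakrishnan \cite{MR}, Liu proved that the Albanese variety at level $U$ is isogenous to
\[\prod\nolimits_\mu A_\mu^{\,d(\mu,U)}\]
(\cite{Liu}, Theorem~1.1). The product is over the Galois orbits of all conjugate symplectic automorphic characters $\mu$ of $F'$ of weight one. The infinite components of $\mu$ define a CM type $\Phi_\mu$ of $F'$, and every CM type arises in this way. The abelian variety $A_\mu$ has complex multiplication, with CM type induced from the reflex field of $(F',\Phi_\mu)$. The exponent $d(\mu,U)$ is the dimension of the space of $U$--invariants in a nonzero sum of Weil representations, so it is positive for small $U$.

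Take $F=\QQ(\sqrt2)$ and $F'=F(i)$, and let $\Phi_\mu$ consist of the two embeddings with $i\mapsto i$. The reflex field is $\QQ(i)$, so over $\CC$ the variety $A_\mu$ is isogenous to a power of $\CC/\ZZ[i]$. The commensurator of an arithmetic lattice is dense. We obtain the following statement, which is all that we need from this theory:
\end{abs}

\begin{theorem}\label{liu}
{\rm (Liu).} For every $k\ge2$ there is a ball quotient $\Gamma_0\backslash\ball^k$ which has a nonconstant holomorphic map to $\CC/\ZZ[i]$, and such that the commensurator of $\Gamma_0$ is dense in ${\rm PU}(k,1)$.
\end{theorem}

\begin{abs}\label{notation}
{\bf Notation and conventions.} Manifolds are connected, and $c(X)$ is the total Chern class of $T_X$. Cohomology has complex coefficients unless stated otherwise; this does not affect whether a rational class vanishes. We call a closed complex form {\em Gaussian} if its class lies in the cohomology with coefficients in $\QQ(i)$. Conjugates and wedge products of Gaussian forms are Gaussian. We write $\bar Y$ for the smooth manifold $Y$ with the conjugate complex structure. If $Y$ is a ball quotient, so is $\bar Y$, and its K\"ahler form as in \ref{jets} is $-\theta$.
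\end{abs}


\section{Torus bundles with an affine connection}

The following result reduces our problem to a question about the cohomology ring of a product of ball quotients.

\begin{theorem}\label{bundle}
Let $B=Y_1\times\dots\times Y_r$ be a product of ball quotients, and let $\theta_j$ be the pull--back to $B$ of the K\"ahler form of $Y_j$ from \ref{jets}. Let $\sigma_1,\dots,\sigma_r$ be Gaussian holomorphic $2$--forms on $B$. Then there are a compact complex manifold $X$ of dimension $\dim B+r$ and a holomorphic submersion $\pi:X\to B$ such that
\begin{enumerate}
\item $X$ has a torsion free holomorphic affine connection, and $c(X)=\pi^*c(B)$,
\item the kernel of $\pi^*:H^*(B)\to H^*(X)$ is the ideal generated by the classes $[\theta_j-\sigma_j]$ and $[\theta_j-\bar\sigma_j]$, $j=1,\dots,r$.
\end{enumerate}
\end{theorem}

\begin{proof}
The forms $\omega_j=\theta_j-\sigma_j$ are Gaussian. Choose an integer $m>0$ such that the real and imaginary parts of all $m\omega_j$ have integral periods. Each of these $2r$ real forms is the curvature of a connection on a principal $\RR/\ZZ$--bundle over $B$. Let $\pi:X\to B$ be the fibre product of these bundles. Combining the connection forms in pairs and dividing by $m$, we get complex $1$--forms $\eta_1,\dots,\eta_r$ on $X$ with
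\begin{equation}\label{deta}
d\eta_j=\pi^*(\theta_j-\sigma_j).
\end{equation}
They are invariant under $(\RR/\ZZ)^{2r}$, and the $\eta_j,\bar\eta_j$ restrict to a coframe on each fibre.

Define an almost complex structure on $X$ by letting the $\eta_j$ and the pull--backs of $(1,0)$--forms on $B$ span the forms of type $(1,0)$. Locally on $B$ we have $\omega_j=d\xi_j$ with $\xi_j$ of type $(1,0)$, since $\theta_j$ has a local potential and $\sigma_j$ has a local holomorphic primitive. The $(1,0)$--form $\eta_j-\pi^*\xi_j$ is closed, hence locally equal to $dw_j$ for a function $w_j$. The $w_j$ and local coordinates on $B$ are holomorphic coordinates on $X$. So $X$ is a complex manifold and $\pi$ is holomorphic.

\medskip

\noindent 1.) Let $\pi_j:X\to Y_j$ be the projection, and let $E_j\subset\Omega^1_X$ be the smooth subbundle spanned by $\pi_j^*\Omega^1_{Y_j}$ and $\eta_j$. The $(1,1)$--part of (\ref{deta}) reads
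\[\bar\partial\eta_j=\pi^*\theta_j.\]
The right hand side is a $(0,1)$--form with values in $\pi_j^*\Omega^1_{Y_j}$. Therefore $E_j$ is a holomorphic subbundle. It is the pull--back of an extension of $\cO_{Y_j}$ by $\Omega^1_{Y_j}$ whose class is, up to sign, the K\"ahler class. Multiplying an extension class by a nonzero constant does not change the middle term, so (\ref{ext}) gives
\begin{equation}\label{cotangent}
\Omega^1_X=\bigoplus_{j=1}^rE_j\simeq\bigoplus_{j=1}^r\pi_j^*J_{Y_j}.
\end{equation}
In particular $c(X)=\pi^*c(B)$.

Let $\nabla_j$ be the pull--back to $\pi_j^*K_{Y_j}$ of the Chern connection of $K_{Y_j}$. Since $\eta_j$ has type $(1,0)$, the connection $\nabla_j+2\pi i\,\eta_j$ still has $(0,1)$--part $\bar\partial$. By (\ref{deta}) its curvature is the pull--back of
\[-2\pi i\,\theta_j+2\pi i\,(\theta_j-\sigma_j)=-2\pi i\,\sigma_j,\]
which has type $(2,0)$. This connection is thus holomorphic, and $a(\pi_j^*K_{Y_j})=0$. Now (\ref{scalar}) gives $a(\pi_j^*J_{Y_j})=0$. By (\ref{cotangent}) and \ref{conn}, $X$ has a torsion free holomorphic affine connection.

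\medskip

\noindent 2.) Let $A$ be the complex de Rham algebra of $B$, and let $\Lambda$ be the exterior algebra on the $2r$ symbols $\eta_j,\bar\eta_j$. The cohomology of $X$ is computed by the forms invariant under $(\RR/\ZZ)^{2r}$, that is, by
\[A\otimes\Lambda,\qquad d\eta_j=\omega_j,\quad d\bar\eta_j=\bar\omega_j.\]
Since $B$ is compact K\"ahler, the subalgebra $A'=\ker d^c$ gives quasi--isomorphisms of differential graded algebras
\[(A,d)\longleftarrow(A',d)\lra(H^*(B),0),\]
where the second map sends a closed form to its class (\cite{DGMS}, \S6). The forms $\theta_j$, $\sigma_j$, $\bar\sigma_j$ are closed and of pure type, so $\omega_j,\bar\omega_j\in A'$. Adjoin the generators of $\Lambda$ to all three algebras, one at a time. By the five lemma both maps remain quasi--isomorphisms.

Hence $H^*(X)$ is the homology of the Koszul complex $H^*(B)\otimes\Lambda$ of the elements $[\omega_j],[\bar\omega_j]$, and $\pi^*$ is induced by $u\mapsto u\otimes1$. The differential of this complex lowers the degree in $\Lambda$ by exactly one. So $u\otimes1$ is a boundary if and only if $u$ lies in the ideal generated by the $[\omega_j]$ and $[\bar\omega_j]$.
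\end{proof}

\begin{remark}
Complex structures on torus bundles whose curvature has no $(0,2)$--part are standard; see \cite{Hof}. If $B$ is a curve, then $\sigma_1=0$, and we recover the affine connections on elliptic surfaces with odd first Betti number (\cite{Mae}, \cite{IKO}). Whenever all $\sigma_j$ vanish, 2.) and (\ref{chernY}) show that the rational Chern classes of $X$ are zero. The forms $\sigma_j$ leave (\ref{cotangent}) unchanged, but they move the kernel of $\pi^*$.
\end{remark}

\begin{corollary}\label{three}
Let $Y$ be a ball quotient of dimension two with a Gaussian holomorphic $2$--form $\sigma\ne0$. Then the threefold $X$ associated with $B=Y$ and $\sigma_1=\sigma$ has $c_1(X)\ne0$ in $H^2(X,\QQ)$.
\end{corollary}

\begin{proof}
We have $c_1(X)=-\pi^*[\theta]$. If this class were zero, then
\[[\theta]=b\,[\theta-\sigma]+b'\,[\theta-\bar\sigma]\]
for some $b,b'\in\CC$. The Hodge components of type $(2,0)$ and $(0,2)$ give $b=b'=0$, which contradicts $[\theta]\ne0$.
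\end{proof}


\section{Construction of the examples}

For the higher Chern classes we need $2$--forms that are closely tied to the canonical class. They come from the next proposition. Its proof is an averaging argument over Hecke translates, of the kind used by Venkataramana \cite{Ven} to study cup products.

\begin{proposition}\label{hecke}
For every $k\ge2$ there are a ball quotient $Y$ of dimension $k$ and finitely many Gaussian holomorphic $1$--forms $\alpha_\nu,\beta_\nu$ on $Y$ such that
\begin{equation}\label{theta}
[\theta]=\sum\nolimits_\nu[\alpha_\nu\wedge\bar\beta_\nu]\quad\mbox{in } H^2(Y).
\end{equation}
\end{proposition}

\begin{proof}
Let $\Gamma_0$ be as in Theorem~\ref{liu}, and let $G$ be its commensurator. Below, $\Gamma$ and $\Gamma'$ denote subgroups of finite index in $\Gamma_0$. Let $S$ be the set of holomorphic $1$--forms on $\ball^k$ which descend to a Gaussian form on some $\Gamma\backslash\ball^k$. It is stable under $G$. It contains a nonzero form, namely the pull--back of $dz$ from $\CC/\ZZ[i]$.

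Let $H$ be the direct limit of the spaces $H^2(\Gamma\backslash\ball^k)$. By Hodge theory, $H$ is the space of harmonic $2$--forms on $\ball^k$ which are invariant under some $\Gamma$. The $L^2$--products on the quotients, divided by their volumes, define an inner product on $H$. The group $G$ acts unitarily on $H$ and fixes $\theta$. Let $W\subset H$ be the complex span of the classes $[\alpha\wedge\bar\beta]$ with $\alpha,\beta\in S$. It is stable under $G$, and it is the union of the finite dimensional subspaces $W^\Gamma$.

Let $u_\Gamma$ be the orthogonal projection of $\theta$ to $W^\Gamma$. If $\Gamma'$ is normal in $\Gamma$, then $\Gamma$ preserves $W^{\Gamma'}$ and fixes $\theta$, so it fixes $u_{\Gamma'}$. Hence $u_{\Gamma'}\in W^\Gamma$, and $u_{\Gamma'}=u_\Gamma$. Any two of our subgroups contain a common one which is normal in $\Gamma_0$. Therefore $u=u_\Gamma$ does not depend on $\Gamma$, and it is the unique element of $W$ with $\theta-u\perp W$.

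By uniqueness, $u$ is fixed by $G$. Since $G$ is dense, the harmonic form $u$ is invariant under ${\rm PU}(k,1)$, so it is a multiple of $\theta$. For $0\ne\alpha\in S$, the inner product of $[i\alpha\wedge\bar\alpha]$ with $\theta$ is a positive multiple of
\[\int_{\Gamma\backslash\ball^k}i\alpha\wedge\bar\alpha\wedge\theta^{k-1}>0.\]
Thus $u\ne0$, and $\theta\in W$.

On a suitable $Y=\Gamma\backslash\ball^k$, the class $[\theta]$ is therefore a complex linear combination of finitely many classes $[\alpha_\nu\wedge\bar\beta_\nu]$ with $\alpha_\nu,\beta_\nu$ Gaussian. All these classes, including $[\theta]$, lie in $H^2(Y,\QQ(i))$. So the coefficients can be chosen in $\QQ(i)$, and we absorb them into the $\alpha_\nu$.
\end{proof}

\begin{proposition}\label{main}
Let $k\ge2$, and let $t\ne0$ be rational. There is a compact complex manifold $X_{k,t}$ of dimension $2k+2$ with a torsion free holomorphic affine connection and with the following property. The subalgebra of $H^*(X_{k,t},\QQ)$ generated by the Chern classes has a graded algebra homomorphism to $\QQ[h]/(h^{k+1})$, where $\deg h=2$, under which
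\begin{equation}\label{total}
c(X_{k,t})\longmapsto(1-h)^{k+1}(1+t^2h)^{k+1}.
\end{equation}
\end{proposition}

\begin{proof}
Take $Y$, $\alpha_\nu$, $\beta_\nu$ from Proposition~\ref{hecke}. Let $B=Y\times\bar Y$, with projections $q_1,q_2$. In the notation of Theorem~\ref{bundle},
\[\theta_1=q_1^*\theta,\qquad\theta_2=-q_2^*\theta.\]
The forms $\bar\beta_\nu$ are holomorphic on $\bar Y$, so
\[\sigma=\sum\nolimits_\nu q_1^*\alpha_\nu\wedge q_2^*\bar\beta_\nu\]
is a Gaussian holomorphic $2$--form on $B$. Let $\pi:X_{k,t}\to B$ be the manifold given by Theorem~\ref{bundle} for
\[\sigma_1=t^{-1}\sigma,\qquad\sigma_2=-t\sigma.\]

Using the K\"unneth formula, define
\[\varphi:H^*(B)=H^*(Y)\otimes H^*(Y)\lra H^*(Y),\qquad u\otimes v\longmapsto t^{\deg v}\,u\cup v.\]
This map rescales the grading of the second factor and then restricts to the diagonal. It is therefore a homomorphism of graded algebras, and it commutes with complex conjugation. By (\ref{theta}),
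\[\varphi[\theta_1]=[\theta],\qquad\varphi[\theta_2]=-t^2[\theta],\qquad\varphi[\sigma]=t[\theta].\]
So $\varphi$ annihilates $[\theta_1-\sigma_1]$, $[\theta_2-\sigma_2]$ and their conjugates. By Theorem~\ref{bundle} it factors through the algebra $\pi^*H^*(B)$, which contains the Chern classes of $X_{k,t}$.

Finally, (\ref{chernY}) gives $c(B)=(1-q_1^*h)^{k+1}(1+q_2^*h)^{k+1}$, and $\varphi$ maps this to the right hand side of (\ref{total}). As $h$ is a K\"ahler class on the $k$--dimensional manifold $Y$, it generates a subalgebra isomorphic to $\QQ[h]/(h^{k+1})$.
\end{proof}

\begin{example}
On the sixfold $X_{2,1}$ the class $\pi^*[\theta_1+\theta_2]$ vanishes, so $c_1=0$ in rational cohomology. The right hand side of (\ref{total}) is $1-3h^2$, so $c_2\ne0$.
\end{example}

We now prove the Theorem of the introduction. Taking the product with a complex torus preserves the existence of an affine connection and the nonvanishing of any polynomial in the Chern classes. We may therefore raise the dimension freely.

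Consider first 1.) for $k=1$. Let $Y$ be the surface from Proposition~\ref{hecke}. Since $[\theta]^2\ne0$, squaring (\ref{theta}) shows that some $\alpha_\nu\wedge\alpha_{\nu'}$ is nonzero. Corollary~\ref{three}, applied to this form, gives a threefold $X_1$ with $c_1(X_1)\ne0$.

For $k\ge2$, write the image of $c_j(X_{k,t})$ under (\ref{total}) as $b_j(t)h^j$. For $1\le j\le k$, the coefficient $b_j$ is a polynomial in $t$ with
\begin{equation}\label{atzero}
b_j(0)=(-1)^j\binom{k+1}{j}\ne0.
\end{equation}
Choose a rational $t\ne0$ which is not a root of $b_1\cdots b_k$. Every monomial of weight $j\le k$ in the Chern classes then maps to a nonzero multiple of $h^j$, so it is nonzero. This proves 1.). The total Pontryagin class maps to $(1+h^2)^{k+1}(1+t^4h^2)^{k+1}$, which shows that $p_j\ne0$ for $2j\le k$.

For 2.) we use Thom's argument for the independence of characteristic numbers (\cite{MS}, \S16). Let $s_j$ be the $j$--th power sum of the Chern roots, regarded as a polynomial in the Chern classes. It is additive on direct sums. We have $s_1(X_1)\ne0$. For $j\ge2$ put $X_j=X_{j,2}$. By (\ref{total}), the class $s_j(X_j)$ maps to
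\[(j+1)\bigl((-1)^j+4^j\bigr)h^j\ne0.\]
Thus for every $j\ge1$ we have $\dim X_j\le3j$, and there is a linear form $f_j$ on $H^{2j}(X_j,\QQ)$ with $f_j(s_j(X_j))=1$. Extend $f_j$ by zero to the other degrees.

Write $P=\sum_\lambda e_\lambda s_\lambda$, where $\lambda$ runs over the partitions of $k$ and $s_\lambda=\prod_ms_{\lambda_m}$. Among the partitions with $e_\lambda\ne0$, choose one, $\lambda=(\lambda_1,\dots,\lambda_l)$, with the largest number of parts. Put
\[X=X_{\lambda_1}\times\dots\times X_{\lambda_l},\qquad f=f_{\lambda_1}\otimes\dots\otimes f_{\lambda_l}.\]
By additivity, $f(s_\kappa(X))$ is a sum over the ways of distributing the parts of $\kappa$ among the factors so that the $m$--th factor receives total weight $\lambda_m$. If $\kappa$ has at most $l$ parts, such a distribution exists only for $\kappa=\lambda$, and then each distribution contributes $1$. Hence $f$ takes a nonzero value on $P(c_1(X),\dots,c_k(X))$. Since $\dim X\le3k$, this proves 2.).

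\begin{corollary}
Let $k\ge2$ and $n\ge2k+2$. There is a compact complex manifold $X$ of dimension $n$ with a holomorphic normal projective connection such that
\[(n+1)^j\,c_j(X)\ne\binom{n+1}{j}\,c_1(X)^j\quad\mbox{in } H^{2j}(X,\QQ)\qquad\mbox{for } 2\le j\le k.\]
\end{corollary}

\begin{proof}
Let $X$ be the product of $X_{k,t}$ with a torus of dimension $n-2k-2$. It has a holomorphic normal projective connection by \ref{conn}. The difference of the two sides is the pull--back of a class on $X_{k,t}$ whose image under (\ref{total}) is $g_j(t)h^j$, where
\[g_j(t)=(n+1)^j\,b_j(t)-\binom{n+1}{j}\,b_1(t)^j.\]
For $j\ge2$ the function
\[m\longmapsto m^{-j}\binom mj=\frac1{j!}\prod_{l=1}^{j-1}\Bigl(1-\frac lm\Bigr)\]
is strictly increasing on the integers $m\ge j$. Since $k+1<n+1$, formula (\ref{atzero}) gives $g_j(0)\ne0$. It remains to choose a rational $t\ne0$ which is not a root of $g_2\cdots g_k$.
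\end{proof}

Taking for $k$ the integer part of $n/2-1$ gives the Corollary of the introduction. For $k\ge2$ our construction uses one elliptic fibre for each of the two factors of $Y\times\bar Y$, and so it does not reach dimension $2k+1$. We do not know whether $c_2$ can be nonzero on a compact fivefold with a holomorphic affine connection.


\end{document}
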